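\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\Ot}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{A proof of the Faudree--Lehel Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{irregularity strength} $s(G)$ of a graph $G$ is the smallest $k$ such that the edges can be given weights from $\{1,\dots,k\}$ with all weighted degrees different. Faudree and Lehel conjectured in 1987 that $s(G)\le n/d+C$ for every $d$-regular graph of order $n$ with $d\ge2$, where $C$ is an absolute constant. This was known for $d\ge n^{0.8+\eps}$, and for smaller degrees up to a factor $1+O(d^{-\beta})$ with $\beta<1/4$. We prove the conjecture for all $n$ and $d$. We also determine $s(G)$ exactly when $G$ is connected, $d\ge3$ and $n\ge d^A$, for an absolute constant $A$. In that case $s(G)$ equals the counting bound $\lceil (n+d-1)/d\rceil$, unless a parity obstruction raises it by one.
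\end{abstract}

\section{Introduction}
For a weighting $f$ of the edges of a simple graph $G$, call $f^V(v)=\sum_{u\in N(v)}f(uv)$ the \emph{value} of the vertex $v$. The \emph{irregularity strength} $s(G)$ is the smallest $k$ for which some $f:E(G)\to\{1,\dots,k\}$ gives all vertices different values. It is finite whenever $G$ has minimum degree at least two.

The parameter goes back to Chartrand, Jacobson, Lehel, Oellermann, Ruiz and Saba~\cite{CJ}. For graphs of order $n$ other than $K_3$, it is at most $n-1$ when finite~\cite{AT,N}. If $G$ is $d$-regular, all values lie between $d$ and $kd$, so
\begin{equation}\label{eq:lower}
s(G)\ge\left\lceil\frac{n+d-1}{d}\right\rceil .
\end{equation}
Faudree and Lehel~\cite{FL} proved $s(G)\le\lceil n/2\rceil+9$ for $d\ge2$ and proposed that \eqref{eq:lower} is always nearly attained. Lehel~\cite{L} attributes the question to Jacobson.

\begin{conjecture}[\cite{FL}]\label{conj}
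For some absolute constant $C$, every $d$-regular graph $G$ of order $n$ with $d\ge2$ satisfies $s(G)\le n/d+C$.
\end{conjecture}

Bounds of order $n/d$ were obtained in restricted ranges by Frieze, Gould, Karo\'nski and Pfender~\cite{FGKP} and by Cuckler and Lazebnik~\cite{CL}, and for all $d$ by Przyby{\l}o~\cite{P1}. Kalkowski, Karo\'nski and Pfender~\cite{KKP} proved $s(G)\le6\lceil n/d\rceil$, and Przyby{\l}o~\cite{P2} reached $(1+o(1))n/d$ for all but extreme degrees. The strongest previous result is the following; see~\cite{PW2} for an analogue in terms of the minimum degree.

\begin{theorem}[Przyby{\l}o and Wei~\cite{PW1}]\label{thm:PW}
For each $\beta\in(0,1/4)$ there is a constant $C$ such that every $d$-regular graph $G$ of order $n$ with $d\ge2$ satisfies $s(G)<\frac nd(1+Cd^{-\beta})+28$, and also $s(G)<n/d+C$ if $n\le d^{1+\beta}$.
\end{theorem}

For fixed $d$, the error term here is linear in $n$. Our main result removes it.

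\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that $s(G)\le n/d+C$ for every $d$-regular graph $G$ of order $n$ with $d\ge2$.
\end{theorem}

We deduce this from two sharper statements, which treat large and small degrees.

\begin{theorem}\label{thm:large}
There is an absolute constant $C_0$ with the following property. If $0<\eps<1/2$, $d$ is sufficiently large in terms of $\eps$, and $d^{1+\eps}\le n\le d^{1/\eps}$, then every $d$-regular graph $G$ of order $n$ satisfies
\[
s(G)\le\left\lceil\frac{n+2C_0\min\{d,\sqrt n\}}{d}\right\rceil+1 .
\]
\end{theorem}

In particular, $s(G)$ is within one of \eqref{eq:lower} in this range once $d\ge2C_0\sqrt n+1$.

\begin{theorem}\label{thm:small}
There is an absolute constant $A$ with the following property. Let $d\ge3$, and let $G$ be a $d$-regular graph of order $n$ in which every component has at least $d^A$ vertices. Then
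\[
s(G)=\left\lceil\frac{n+d-1}{d}\right\rceil+
\begin{cases}1&\text{if $n\equiv1\pmod d$ and $n\equiv2,3\pmod4$,}\\0&\text{otherwise.}\end{cases}
\]
\end{theorem}

Several ingredients come from earlier work. Both constructions start from versions of the random threshold subgraph of~\cite{FGKP}, whose degrees are uniformly distributed by a rank argument of Alon and Wei~\cite{AW}. Pushing errors onto a small set of vertices is the approach of~\cite{P2,PW1}. Corrections of the threshold subgraph appear in two recent papers on the related Alon--Wei conjecture. Montgomery, Pokrovskiy and Sudakov~\cite{MPS} prove its asymptotic form, raising small degrees and lowering large ones as we do. Cao, Tang and Wu~\cite{CTW} prove its exact form for $d\le n^{1/12-\eps}$. Shan and Zhong~\cite{SZ} use the latter result, and also matchings, for the total variant of $s(G)$, in which each vertex has a weight of its own. Without such weights no value can be changed alone, and most of our work goes into cancelling the side effects exactly. The second part of Theorem~\ref{thm:PW} is the only one of these results that our proof invokes.

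\section{Proof of main results}
\subsection{Preliminaries}
Write $V=V(G)$. Subtracting $1$ from each weight of a regular graph shifts all values equally. Hence $s(G)\le K+1$ if and only if some weighting from $\{0,\dots,K\}$ has distinct values, and we work in this form. Constants in $O(\cdot)$ are absolute. Besides the Chernoff bounds and textbook facts on matchings, edge colourings and flows, we need the following.

\begin{lemma}[McDiarmid~\cite{McD}]\label{lem:mcd}
If $Z$ is a function of independent variables, and changing the $j$th changes $Z$ by at most $c_j$, then $\Pr(|Z-\E Z|>t)\le2\exp(-2t^2/\sum c_j^2)$.
\end{lemma}

\begin{lemma}[Finner~\cite{Fin}]\label{lem:finner}
Let $F_1,\dots,F_r\ge0$ be functions of independent variables, each variable affecting at most $d$ of them. Then $\E\prod F_j\le\prod(\E F_j^d)^{1/d}$.
\end{lemma}

\begin{lemma}[Beck and Fiala~\cite{BF}]\label{lem:round}
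Real edge weights can each be rounded up or down so that every value changes by less than $2$.
\end{lemma}

\begin{lemma}[Haxell~\cite{Hax}]\label{lem:hax}
If the vertices of a graph of maximum degree $\Delta\ge1$ are partitioned into sets of size at least $2\Delta$, then some independent set meets all of these sets.
\end{lemma}

\begin{lemma}\label{lem:tree}
Let $T$ be a connected graph and $e:V(T)\to\mathbb Z$. Suppose that $\sum e(v)$ is even and, if $T$ is bipartite, that $e$ has equal sums on the two sides. Then $e=g^V$ for some $g:E(T)\to\mathbb Z$ with $|g|\le2\sum|e(v)|$.
\end{lemma}
\begin{proof}
Take a rooted spanning tree with a proper colouring $\sigma$ by $\pm1$. If $\sum\sigma(v)e(v)=0$, give the edge from $v$ to its parent the weight $\sigma(v)\sum\sigma(u)e(u)$, summed over the subtree rooted at $v$. Otherwise $T$ has an edge $ab$ with $\sigma(a)=\sigma(b)$. Giving it the weight $\frac12\sigma(a)\sum\sigma(v)e(v)$ reduces the problem to the first case.
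\end{proof}

\subsection{Random vertex partition for large degrees}\label{sec:partition}
Here and in Section~\ref{sec:large} we assume the hypotheses of Theorem~\ref{thm:large}. We write $\Ot(g)$ for a quantity of absolute value at most $g(\log d)^{O(1)}$. An event holds \emph{whp} if it fails with probability smaller than any fixed power of $1/d$, so union bounds over $n^{O(1)}$ such events are harmless. For a large constant $C_0$, put
\[
\kappa=\frac nd,\quad M=\kappa+\sqrt n,\quad \Delta=\frac M{\sqrt d},\quad \theta=C_0\min\Big\{1,\frac{\sqrt n}d\Big\},\quad K=\kappa+2\theta,\quad W=\sqrt d\log d .
\]
We shall use $\sqrt\kappa\le\Delta\le2\kappa d^{-\eps/2}$, $\theta d\le C_0\sqrt n$ and $M\le2(\kappa+\theta d)$. The aim is to find distinct values with weights in $\{0,\dots,\lceil K\rceil\}$.

We split $V$ into a small set $S$, low vertices and high vertices. Slightly fewer edges will join low to high vertices than in a uniformly random split. As a result, low vertices start below their target values and high vertices above them, which is the direction in which they can be corrected. The errors left on $S$ are then removed by exchanging targets between other vertices.

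Choose $m$ with $\kappa\log^2d\le2^m<2\kappa\log^2d$, and a random set $S$ of $2^m$ vertices. Whp every vertex has at least one and at most $\Ot(1)$ neighbours in $S$. Identify $S$ with $\{0,1\}^m$, and call two elements that differ only in coordinate $i$ a \emph{link} in direction $i$. Each vertex $v$ of $B=V\setminus S$ chooses uniformly a neighbour $\pi(v)\in S$ and an index $i\le m$. We call $v\pi(v)$ its \emph{primary edge}. Let $P(s,i)$ be the set of vertices that chose $s$ and $i$. Whp all these sets have size at least $d/\Ot(1)$. Fix such choices.

By Vizing's theorem, $G[B]$ has two disjoint matchings with $(1-o(1))n$ edges in total. Deleting at most $n/5$ edges cuts their union into connected pieces with at most $10$ vertices. Thus $B$ is partitioned into \emph{clusters} of size at most $10$, with at least $(0.8-o(1))n$ edges inside clusters.

Given a partition of $B$ into a set $L$ of \emph{low} and a set $H$ of \emph{high} vertices, let $c(v)$ be the number of neighbours of $v\in B$ in the other part. Put $\rho_L=\sum_{v\in L}1/(c(v)+1)$, and define $\rho_H$ likewise.

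\begin{lemma}\label{lem:sides}
There is a partition $B=L\cup H$ with the following properties, where $C_1$ is an absolute constant independent of $C_0$.
\begin{enumerate}
\item[(a)] If $Z$ is any of the sets $N(v)\cap B$, $\pi^{-1}(s)$, $P(s,i)$, then $|Z\cap L|=|Z|/2\pm W/2$. In particular, $c(v)=d/2\pm W$.
\item[(b)] Both $\rho_L$ and $\rho_H$ lie between $\kappa+\kappa/(2d)-C_1\sqrt n/d$ and $\kappa+\Ot(M/d)$.
\item[(c)] For every integer $x$ with $|x-d/2|\le W+2$,
\[
\sum_{v\in L}\min\Big\{1,\frac{x+1}{c(v)+1}\Big\}+\sum_{v\in H}\max\Big\{0,1-\frac{d-x}{c(v)+1}\Big\}=\kappa x+\Ot(M).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put each cluster into $L$ or $H$ by an independent fair coin. Then (a) holds whp by Lemma~\ref{lem:mcd}. For $v\in B$, let $r_v=\Ot(1)$ count its neighbours in $S$ or in its own cluster, and let $h_v$ count its other neighbours that are high. The variable $h_v$ is independent of the side of $v$, has mean $(d-r_v)/2$, and has variance between $(d-r_v)/4$ and $10d/4$. If $v$ is low, then $c(v)=h_v$.

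For (b), let $\rho'=\sum_{v\in L}1/(\max\{h_v,d/3\}+1)$, which equals $\rho_L$ when (a) holds. With $\xi=h_v+1-d/2$ we have, for $h_v\ge d/3$,
\[
\frac1{h_v+1}=\frac2d\Big(1-\frac{2\xi}d+\frac{4\xi^2}{d^2}+O\Big(\frac{|\xi|^3}{d^3}\Big)\Big).
\]
Here $\E\xi=1-r_v/2$, and $\xi=\Ot(\sqrt d)$ whp. So the expected contribution of $v$ to $\rho'$ lies between $1/d+(r_v-1-o(1))/d^2$ and $1/d+\Ot(1/d^2)$. Since $\sum_{v\in B}r_v\ge d|S|+(1.6-o(1))n$, we obtain
\[
\kappa+(0.6-o(1))\kappa/d\le\E\rho'\le\kappa+\Ot(\kappa/d).
\]
One coin changes $\rho'$ by $O(1/d)$. By Lemma~\ref{lem:mcd} and symmetry, (b) holds with probability at least $0.9$ for a suitable $C_1$.

For (c), write $x=d/2+y$ and $h_v=d/2+\delta_v$, and let $\sigma_v$ be $1$ on $L$ and $-1$ on $H$. Assume (a). Up to $\Ot(1/d)$, the summand of $v$ is $1-2(\delta_v-y)_+/d$ if $v$ is low, and $2(y-\delta_v)_+/d$ if $v$ is high. In both cases this expression equals
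\[
\frac12+\frac{y-\delta_v}d+\sigma_v\Big(\frac12-\frac{|y-\delta_v|}d\Big).
\]
The sum of these terms over $B$ has mean $\kappa x+\Ot(\kappa)$, because $\sigma_v$ is independent of $\delta_v$ and $\E\delta_v=\Ot(1)$. One coin changes the sum by $O(1)$, so whp it is within $\Ot(\sqrt n)$ of its mean.
\end{proof}

Fix this partition. Let $Y_v$, $v\in B$, be independent and uniform in $[0,1]$. The \emph{level} $b(v)$ is the number of neighbours $u$ of $v$ in the other part with $Y_u<Y_v$. It is uniform on $\{0,\dots,c(v)\}$. Although levels are dependent, they are as concentrated as independent variables. We prove this with Finner's inequality, whose use for tail bounds is known from~\cite{GLSS}.

\begin{lemma}\label{lem:conc}
Let $Z\subseteq L$ or $Z\subseteq H$, and let $I$ be an interval of integers. Let $X$ be the number of $v\in Z$ with $b(v)\in I$, and let $\mu=\E X$. Then $X=\mu+\Ot(1+\sqrt\mu)$ whp, and $\E(X-\mu)^4=O(\mu^2)$ if $\mu\ge1$.
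\end{lemma}
\begin{proof}
Say $Z\subseteq L$. Given $(Y_u)_{u\in H}$, the levels in $Z$ are independent. The labels of the high neighbours of $v$ cut $[0,1]$ into $c(v)+1$ spacings, and the conditional probability $p_v$ that $b(v)\in I$ is the total length of $j_v=|I\cap[0,c(v)]|$ of them. So $p_v$ has a beta distribution, and its product with an independent $\mathrm{Gamma}(c(v)+1)$ variable is $\mathrm{Gamma}(j_v)$. Jensen's inequality gives $\E e^{tp_v}\le(1-t/(c(v)+1))^{-j_v}$ for all $t<c(v)+1$.

Let $|\lambda|\le1/10$ and $\tau=e^\lambda-1$. By Lemma~\ref{lem:finner}, and since $c(v)\ge d/3$,
\[
\E e^{\lambda X}\le\E\prod_{v\in Z}e^{\tau p_v}\le\prod_{v\in Z}\Big(1-\frac{d\tau}{c(v)+1}\Big)^{-j_v/d}\le e^{\mu(\tau+3\tau^2)}\le e^{\mu(\lambda+5\lambda^2)}.
\]
Both assertions follow on taking $\lambda=\pm1/(10+10\sqrt\mu)$.
\end{proof}

Put $k^*=\lfloor d/2-W\rfloor$. A vertex of $B$ is \emph{outer} if its level is below $k^*$, and \emph{central} otherwise. An outer vertex is \emph{middle} if its level is at least $d/10$. For $0\le k<k^*$, the \emph{classes} $L_k$ and $H_k$ consist of the low and the high vertices of level $k$. Put $n_k=\sum_{j<k}|L_j|$. Finally, let $z(v)=b(v)$ on $L$ and $z(v)=d-b(v)$ on $H$.

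\begin{lemma}\label{lem:levels}
If $C_0$ is large enough, the following hold simultaneously with positive probability, and (1) and (4) also hold for $H$ in place of $L$.
\begin{enumerate}
\item[(1)] For all intervals of integers $I\subseteq[0,k^*)$ and all $v\in V$,
\[
\sum_{k\in I}|L_k|=\kappa|I|+\Ot(\Delta\sqrt{|I|}),\qquad\sum_{k\in I}|N(v)\cap L_k|=|I|+\Ot(\sqrt{|I|}).
\]
\item[(2)] In each $\pi^{-1}(s)$, the numbers of low and of high middle vertices differ by $\Ot(\sqrt d)$.
\item[(3)] For each integer $x$ with $|x-d/2|\le W+2$, there are $\kappa x+\Ot(M)$ vertices with $z(v)\le x$.
\item[(4)] $n_k\ge\kappa k+\kappa k/(4d)-\theta d/6$ for all $k\le k^*$.
\item[(5)] For each link $ss'$ in direction $i$, at least $d^{1-\eps/8}$ middle classes $L_k$ meet both $P(s,i)$ and $P(s',i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemmas~\ref{lem:sides} and~\ref{lem:conc} show directly that (1)--(3) hold whp.

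For (4), take $C_0$ so large that $C_1\sqrt n\le\kappa/8+\theta d/12$. When $\theta=C_0$, this uses $\sqrt n=\sqrt{\kappa d}$ and the AM--GM inequality. By Lemma~\ref{lem:sides}(b), it then suffices that $Z_k=n_k-k\rho_L$ satisfies
\begin{equation}\label{eq:Z}
|Z_k|\le\kappa k/(8d)+\theta d/12\qquad(1\le k\le k^*).
\end{equation}
Lemma~\ref{lem:conc} gives $\E(Z_k-Z_{k'})^4=O(\kappa^2(k-k')^2)$. Let $r\le d$ be a power of two. Each $Z_k$ with $k\le r$ is a sum of increments over dyadic intervals, at most one of each length. Hence
\[
\Big\|\max_{k\le\min\{r,k^*\}}|Z_k|\Big\|_4\le\sum_{2^j\le r}O\big((r2^{-j}\cdot\kappa^24^j)^{1/4}\big)=O(\sqrt{\kappa r}).
\]
So \eqref{eq:Z} fails for some $k\in(r/2,r]$ with probability $O((\kappa r)^2/(\kappa r/d+\theta d)^4)$. If $\theta d=C_0\sqrt n$, the sum of these bounds over $r$ is $O(C_0^{-4})$. If $\theta=C_0$, splitting the sum at $\kappa r=C_0d^2$ gives two geometric series with total $O(C_0^{-2})$. Thus (4) holds on both sides with probability at least $0.9$.

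For (5), let $P=P(s,i)\cap L$ and $P'=P(s',i)\cap L$. These are disjoint and have size at least $d/\Ot(1)$. Let $J$ be the set of middle levels that occur in $P$. Whp at least half of $P$ is middle and, by (1), each class contains $\Ot(1)$ vertices of $P\cup P'$. Hence $|J|\ge d/\Ot(1)$.

Put $\gamma=d^{-\eps/16}$. Whp each $v\in P'$ has only $O(\gamma d)$ spacings shorter than $\gamma/d$. Indeed, expose the labels of its high neighbours one by one. Each falls within $\gamma/d$ of an earlier label, or of $0$ or $1$, with probability $O(\gamma)$, and every short spacing has such a label as an end. Now condition on the labels of $H\cup P$. The vertices of $P'$ independently have their levels in $J$, each with probability at least $(|J|/2)\gamma/d$. Whp at least $\gamma d/\Ot(1)$ of them do, and these occupy at least $d^{1-\eps/8}$ classes.
\end{proof}

\subsection{Assigning weights for large degrees}\label{sec:large}
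Fix labels as in Lemma~\ref{lem:levels}. We start with real weights. An edge between $L$ and $H$ gets weight $\kappa+\theta$ if its low end has the larger label, and $\theta$ otherwise. Every other edge gets weight $K$ if it has a high end, and $0$ otherwise. The resulting \emph{initial values} are
\[
y(v)=\kappa b(v)+\theta c(v)\quad(v\in L),\qquad y(v)=Kd-\kappa b(v)-\theta c(v)\quad(v\in H),
\]
and $y(s)=Kd/2+\Ot(\kappa\sqrt d)$ for $s\in S$. Replacing each weight $w$ by $K-w$ exchanges the roles of low and high vertices. We therefore describe operations on low vertices, and perform their mirror images on high ones. Let $Q$ be the power of two in $(\kappa/160,\kappa/80]$, and let $D=\lceil d^{1-\eps/4}\rceil$. Note that $\Ot(\Delta)=o(Q)$.

\paragraph{Step 1.} We give the vertices distinct \emph{targets} $t(v)\in\{t_0,\dots,t_0+n\}$, where $t_0=\lfloor\theta d\rfloor$. The classes $L_0,L_1,\dots$ receive consecutive blocks from the bottom, and $H_0,H_1,\dots$ receive consecutive blocks from the top. Of the remaining integers, we omit the first or the second so that the sum of all targets is even. We give the smallest $|S|$ of the rest to $S$, and the others to the central vertices in increasing order of $z$.

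All of $B$ is now ordered by $z$, and $y(v)=\kappa z(v)+O(\theta d)$. Hence Lemma~\ref{lem:levels}(3) gives
\begin{equation}\label{eq:central}
t(v)-y(v)=\Ot(M)\ \text{ for central $v$},\qquad t(s)=Kd/2+\Ot(\kappa\sqrt d+M)\ \text{ for $s\in S$}.
\end{equation}
It remains to order each class within its block. Let $\bar t_k$ be the midpoint of the block of $L_k$. For a link $ss'$ in direction $i$, a \emph{$\delta$-switch from $s'$ to $s$} is a pair of low middle vertices $u\in P(s,i)$, $u'\in P(s',i)$ with $t(u')=t(u)+\delta$.

\begin{claim}\label{cl:switch}
The classes can be ordered so that the following hold.
\begin{enumerate}
\item[(i)] There is a family of pairwise disjoint switches that contains, for each link and each $\delta\in\{1,2,4,\dots,Q/2\}$, at least $D/3$ $\delta$-switches in either direction.
\item[(ii)] For every $v$, $\sum_k\sum_{u\in N(v)\cap L_k}(t(u)-\bar t_k)=\Ot(\kappa\sqrt d)$, and likewise for $H$.
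\end{enumerate}
\end{claim}
\begin{proof}
For each link and each $\delta$, select $D$ pairs in $P(s,i)\times P(s',i)$, each pair within one low middle class. All pairs of a link are to lie in different classes, and no class is to contain more than $\kappa/10$ selected vertices. Only $\Ot(\kappa D)$ vertices are selected in total, so at any time only $\Ot(D)$ classes are unavailable. Lemma~\ref{lem:levels}(5) therefore allows a greedy selection.

Each block has length $(1+o(1))\kappa$, so we can greedily place every pair at its prescribed distance $\delta$. Place the other vertices arbitrarily. Then reverse the order of each class independently with probability $1/2$. Property (i) holds whp by the Chernoff bound. In (ii), the inner sums are independent, symmetric and $\Ot(\kappa)$, so Lemma~\ref{lem:mcd} applies.
\end{proof}

\paragraph{Step 2.} We now bring every vertex of $B$ to its target. For a low outer vertex $v$, put $\psi(v)=t(v)-y(v)-Q$ if $v$ is middle, and $\psi(v)=t(v)-y(v)$ otherwise. Since $c(v)\le0.51d$, parts (4) and (1) of Lemma~\ref{lem:levels} give
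\begin{equation}\label{eq:psi}
\theta d/4+\kappa b(v)/(8d)\le\psi(v)\le\Ot(M).
\end{equation}
The mirror quantity for high vertices has the same form, with $t_0$ replaced by $2\theta d-t_0$.

\begin{claim}\label{cl:equi}
There is a number $\Psi=\Omega(Md)$ such that, for every $v$, the sum of $\psi$ over the low outer neighbours of $v$ is $(1+\Ot(d^{-1/2}))\Psi$.
\end{claim}
\begin{proof}
Put $\alpha_j=|L_j|-\kappa$, $\xi_k=|N(v)\cap L_k|-1$ and
\[
g(k)=t_0+\frac{\kappa-\theta d}2-Q\,\mathbf 1_{k\ge d/10}+\sum_{j<k}\alpha_j,\qquad\Psi=\sum_{k<k^*}g(k).
\]
For $u\in L_k$ we have $\psi(u)=g(k)+(t(u)-\bar t_k)+\Ot(\Delta)$, because $\alpha_k$ and $\theta W$ are $\Ot(\Delta)$. By Claim~\ref{cl:switch}(ii), the sum in question is $\Psi+\sum_kg(k)\xi_k+\Ot(d\Delta)$.

By Lemma~\ref{lem:levels}(1), the first three terms of $g$ contribute $\Ot(M\sqrt d)=\Ot(d\Delta)$ to $\sum_kg(k)\xi_k$. To bound $\sum_{j<k}\alpha_j\xi_k$, partition the pairs $j<k$ into products of two sibling dyadic intervals, truncated at $k^*$. There are $O(d/r)$ products of side $r$, and each contributes $\Ot(\Delta\sqrt r\cdot\sqrt r)$. So this sum is also $\Ot(d\Delta)$.

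Finally, $v$ has at least $d/3$ low middle neighbours, so \eqref{eq:psi} gives $\Psi=\Omega(Md)$.
\end{proof}

Let $\eta=\Ot(d^{-1/2})$, with $\eta\ge d^{-1/2}$, bound the relative error in Claim~\ref{cl:equi}. We make three changes.
\begin{itemize}
\item Add $(1-2\eta)\psi(u)\psi(v)/\Psi$ to each edge $uv$ between low outer vertices. The value of such a vertex $v$ grows by between $(1-3\eta)\psi(v)$ and $(1-\eta)\psi(v)$. By \eqref{eq:psi}, the part of $\psi(v)$ still missing is at least $\theta\sqrt d/4\ge2$ and at most $\Ot(\Delta)$.
\item Bring each low central vertex $v$ to the value $t(v)-2$. An increase is spread evenly over its edges to low middle vertices. A decrease is spread evenly over its edges of weight $\kappa+\theta$ to high middle vertices. There are at least $d/3$ edges of either kind, by Lemma~\ref{lem:levels}(1) and since $c(v)-b(v)\le2W+1$. By \eqref{eq:central}, each edge changes by $\Ot(M/d)$. Every vertex has $\Ot(\sqrt d)$ central neighbours, so the value of a middle vertex changes by $\Ot(\Delta)$.
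\item After both operations and their mirror images, put what each low vertex still lacks on its primary edge. This edge gets weight $Q+\Ot(\Delta)$ for a middle vertex, and a weight between $2$ and $\Ot(\Delta)$ otherwise.
\end{itemize}
All weights remain in $[0,K]$, and every vertex of $B$ is on target. Round the weights by Lemma~\ref{lem:round}. Then restore the values in $B$ by changing each primary edge by at most $1$. The weights now belong to $\{0,\dots,\lceil K\rceil\}$.

\paragraph{Step 3.} For $s\in S$, let $e(s)$ be its target minus its value. By Lemma~\ref{lem:levels}(2), the terms $\pm Q$ on the primary edges at $s$ cancel up to $\Ot(\kappa\sqrt d)$. Together with \eqref{eq:central}, this gives $e(s)=\Ot(d\Delta)$. The total $\sum e(s)$ is $\Ot(n\Delta)$. It is even, because the sum of all targets and the sum of all values are even.

We first make the total zero. Suppose it is negative; the other case is the mirror image. The low middle vertices induce a graph of order at least $0.3n$ and minimum degree at least $d/3$, which has a matching of size $\Omega(n)$. Raise the edges of this matching by integers of size $\Ot(\Delta)$ with sum $|\sum e(s)|/2$, and lower the primary edges of their ends by the same amounts. The values in $B$ do not change. Now $\sum e(s)=0$, and
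\[
E:=\max|e(s)|=\Ot(d\Delta)=\Ot(\kappa d^{1-\eps/2})=o(QD).
\]

Averaging $e$ across the links in direction $1$, then direction $2$, and so on, turns it into the zero function and moves at most $E$ along each link. By the integrality of flows, the same can be done by moving an integer amount of at most $E$ along each link.

Suppose the link $ss'$ has to raise the value of $s$, and lower that of $s'$, by $j\in[0,E]$. Write $j$ as a sum of at most $D/3$ terms $Q/2$ and of distinct smaller powers of two. For each term $\delta$, take an unused $\delta$-switch $(u,u')$ from $s'$ to $s$. Add $\delta$ to $us$ and subtract $\delta$ from $u's'$. Both edges had weight $Q+o(Q)$, so their weights stay admissible. The vertices $u$ and $u'$ merely exchange values.

After all links are processed, every vertex of $S$ is on target, and the values in $B$ are a permutation of the targets of $B$. This proves Theorem~\ref{thm:large}.\qed

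\subsection{Random weighting for small degrees}\label{sec:uniform}
Here and in Section~\ref{sec:small} we assume the hypotheses of Theorem~\ref{thm:small}, and notation starts afresh. Let $q=\Lambda d$ for a large absolute constant $\Lambda$, and let $R=q^{13}$. Choose $A$ so that $d^A\ge R^{30}$ for all $d\ge3$. We first construct a real weighting whose values are almost uniformly distributed.

\begin{lemma}\label{lem:factor}
The graph $G$ has a spanning subgraph $F$ whose components are paths with one or two edges, at most $2n/15$ of them with two edges.
\end{lemma}
\begin{proof}
By the Tutte--Berge formula, for some $U\subseteq V$ a maximum matching misses $\mathrm{odd}(G-U)-|U|$ vertices. This is at most $\sum(1-\partial Z/d)$, summed over the odd components $Z$ of $G-U$, where $\partial Z$ counts the edges leaving $Z$. We check that each term is at most $2|Z|/15$.

This is clear if $\partial Z\ge d$. If $\partial Z=0$, then $|Z|\ge d^A$. Otherwise $|Z|\ge d+1$. For odd $d$ we get $|Z|\ge d+2$, and $1-1/d\le2(d+2)/15$. For even $d$ we get $\partial Z\ge2$, and $1-2/d\le2(d+1)/15$.

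The missed vertices are independent. As there is no augmenting path, they send at most $\max\{d-1,2\}\le d$ edges to the ends of any matching edge. By Hall's theorem, they can be attached to distinct matching edges.
\end{proof}

\begin{lemma}\label{lem:uniform}
There are a weighting $x:E(G)\to[0,1]$ and a matching $\cD$ with the following properties. For each edge of $\cD$ there is a number $k$, its \emph{class}, such that each of its ends has $k$ other edges of weight $1$ and $d-1-k$ other edges of weight $0$. Moreover, every interval $I\subseteq[0,d]$ contains the values of $n|I|/d\pm n^{2/3}$ vertices, and the common values of the ends of at least $n|I|/(60d^2)-n^{2/3}$ edges of $\cD$.
\end{lemma}
\begin{proof}
Take $F$ from Lemma~\ref{lem:factor} and independent uniform $X_v\in[0,1]$. An edge $uv$ outside $F$ gets weight $1$ if $X_u+X_v>1$, and $0$ otherwise. Let $N_v$ be the neighbourhood of $v$ in $G-E(F)$, and let $k_v$ be the total weight on the edges from $v$ to $N_v$. Then $k_v$ is determined by the rank of $1-X_v$ among the labels of $N_v$, so it is uniform on $\{0,\dots,|N_v|\}$.

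For $ab\in E(F)$ and all $i\le|N_a|$, $j\le|N_b|$ we have
\begin{equation}\label{eq:joint}
\frac1{2d(|N_b|+1)}\le\Pr(k_a=i,\ k_b=j)\le\frac2{(|N_a|+1)(|N_b|+1)}.
\end{equation}
For the lower bound, fix the relative order of $1-X_b$ and the labels of $N_a\cup N_b$. This determines $k_b$. The number $1-X_a$ is equally likely to fall in each of at most $2d$ gaps, and at least one gap gives $k_a=i$. For the upper bound, the probability is the expected product of a spacing of the labels of $N_a$ and a spacing of those of $N_b$. A spacing of $r$ uniform points has second moment $2/((r+1)(r+2))$, so the Cauchy--Schwarz inequality applies.

On a two-edge path $ucv$ of $F$, take a new uniform $U\in[0,1]$ and put
\[
x(uc)=U,\qquad x(cv)=\frac{k_c+U}{d-1}.
\]
The values $k_u+U$ of $u$ and $d\cdot x(cv)$ of $c$ are uniform on $[0,d]$. For an integer $k\in[0,d-1]$ and $z\in[0,1)$, the value of $v$ has density $g_k(z)/d$ at $k+z$, where
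\[
g_k(z)=d(d-1)\Pr\big(k_v=k,\ k_c=\lfloor(d-1)z\rfloor\big).
\]
We have $\sum_kg_k(z)=d$, $\int_0^1g_k=1$ and, by \eqref{eq:joint}, $0\le g_k\le2$.

The one-edge paths will compensate for the deviation of $g_k$ from $1$. Let $n_3$ be the number of two-edge paths, and let $n_2=n-3n_3\ge3n/5$. Put $h_k=-(2/n_2)\sum(g_k-1)$, summed over the two-edge paths. Then $|h_k|\le4/9$, $\sum_kh_k=0$ and $\int_0^1h_k=0$. On a one-edge path $ab$ with $k_a=i$ and $k_b=j$, draw $x(ab)$ with density
\[
1+\frac{h_i(z)+h_j(z)}{2d^2\Pr(k_a=i,\ k_b=j)} .
\]
By \eqref{eq:joint}, this is a probability density and is at least $1/9$. The value of either end then has density $(1+h_k(z)/2)/d$ at $k+z$. So the densities of all $n$ values add up to exactly $n/d$ throughout $[0,d]$.

Let $\cD$ consist of the one-edge paths with $k_a=k_b$. Their common values have total density at least $\frac{n_2}2\cdot\frac1{2d^2}\cdot\frac19\ge n/(60d^2)$. The weighting is a function of at most $2n$ independent variables, each affecting $O(d)$ values. Since $n\ge R^{30}$, Lemma~\ref{lem:mcd} and a union bound over the intervals with ends in $\frac1n\mathbb Z$ finish the proof.
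\end{proof}

\subsection{Assigning weights for small degrees}\label{sec:small}
Let $K=\lceil(n-1)/d\rceil$ if $n\equiv0,1\pmod4$, and $K=\lceil n/d\rceil$ otherwise. The formula in Theorem~\ref{thm:small} equals $K+1$. It is a lower bound by \eqref{eq:lower} and parity: in the exceptional case, equality in \eqref{eq:lower} would force the values $0,\dots,n-1$, whose sum is odd. For the upper bound, put
\[
\omega=\lfloor K/q^6\rfloor,\qquad\mu=\lfloor K/q^{10}\rfloor,\qquad p=\lfloor K/R^3\rfloor,\qquad\ell=\lfloor K/R^5\rfloor .
\]
Note that $n^{2/3}\le\ell/R^3$. Let $\Theta=\{0,\dots,n-1\}$ if $n\equiv0,1\pmod4$. Otherwise, obtain $\Theta$ from $\{0,\dots,n\}$ by deleting $2dp$ or $2dp+1$ so that the sum becomes even. We construct a weighting from $\{0,\dots,K\}$ whose set of values is exactly $\Theta$.

Start with the weights $\lfloor p+(K-2p)x(e)\rfloor\in[p,K-p]$, where $x$ comes from Lemma~\ref{lem:uniform}. Call the resulting values \emph{original}. They have the following properties.
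\begin{enumerate}
\item[(O1)] For $0\le y\le Kd$, there are $y+O(dp)$ vertices with original value below $y$.
\item[(O2)] An interval $I\subseteq[dp,Kd-dp]$ of at least $\ell$ integers contains the original values of at most $(1+q^{-2})|I|$ vertices, and of at least $|I|/(70d)$ edges of $\cD$.
\item[(O3)] At either end of an edge of $\cD$ of class $k$, the other edges have total weight $kK+(d-1-2k)p$. Each class contains at least $K/(70d)$ edges.
\end{enumerate}
Step 1 reserves vertices for the extreme values and for a final parity and balance correction. Step 2 gives all other vertices targets close to their values, using edges of $\cD$ to fill the gaps. Step 3 removes the remaining small errors along trees.

\paragraph{Step 1.} Partition $V$ into \emph{cells}, each spanned by a fixed tree and having between $R$ and $2dR$ vertices. To do so, repeatedly cut a minimal rooted subtree with at least $R$ vertices off a spanning tree of a component, and join the remainder to an adjacent cell. The number $N$ of cells satisfies $n/(2dR)\le N\le n/R$.

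Choose a set $X$ of $4dp$ leaves of the cell trees such that no cell comes within distance $2$ of two of them. This can be done greedily, since each choice excludes $O(d^5R)$ vertices and $d^6pR\le N/q$.

In each cell tree, discard the $O(d^3)$ edges within distance $2$ of $X$, and split the rest into $14$ sets of size at least $R/15$. Every edge is within distance $2$ of $O(d^3)$ others. By Lemma~\ref{lem:hax}, we can choose $14$ \emph{balancing edges} in each cell tree, all at pairwise distance at least $3$. Call their ends and the vertices of $X$ \emph{reserved}. Every other vertex has at most two reserved neighbours, and so has an unreserved one.

Give the vertices of $X$ the $2dp$ smallest and the $2dp$ largest elements of $\Theta$ as targets. Realize these values by resetting their edges within $[0,K]$. Reset all edges at the ends of balancing edges to $p$. Let $J$ consist of the $28N$ smallest remaining elements of $\Theta$, and let $\Omega$ consist of the rest. Then $\Omega$ is an interval with one element for each unreserved vertex, and
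\[
[\mu,Kd-\mu]\subseteq\Omega\subseteq[2dp,Kd-2dp].
\]
Partition $\Omega$ into intervals of length between $\ell$ and $2\ell$, called \emph{windows}.

For each unreserved vertex that has a reserved neighbour, or has original value outside $[\mu,Kd-\mu]$, choose an edge to an unreserved vertex. Give the chosen edges independent uniform integer weights in $[K/3,2K/3]$. Call a vertex \emph{touched} if it is reserved or is an end of a chosen edge. There are $O(d^2p+dN+\mu)=O(\mu)$ touched vertices, and all other vertices keep their original values.

An unreserved touched vertex has value in $[K/3,Kd-K/3]$, and takes any given value with probability at most $4/K$. By Lemma~\ref{lem:mcd}, we can fix the new weights so that each window contains the values of at most $\ell/q^2$ such vertices.

\paragraph{Step 2.} Changing the weight of an edge of $\cD$ of class $k$ moves its two ends through roughly $[kK,(k+1)K]$. We make some of these ranges overlap. To \emph{raise} an edge of $\cD$, add $\omega$ to one other edge of weight $p$ at each of its ends. To \emph{lower} it, subtract $\omega$ from one other edge of weight $K-p$ at each end. The far ends of the altered edges are called \emph{displaced}.

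We raise $\omega$ edges in each class $k\le d-2$, and lower $\omega$ edges in each class $k\ge1$. We choose them one at a time, so that the closed neighbourhood of the new edge contains no vertex that
\begin{itemize}
\item is touched, or lies in the closed neighbourhood of an edge chosen earlier;
\item has original value within $3\omega$ of a multiple of $K$; or
\item has original value in a window that already contains the original values of at least $\ell/q^2$ displaced vertices.
\end{itemize}
At most $4d\omega$ vertices are ever displaced, so these conditions describe $O(q^3\omega)$ vertices. They exclude $O(q^4\omega)=O(K/q^2)$ edges of $\cD$, and by (O3) a choice is always available. A displaced value moves by $\omega$ or $2\omega$, stays in $\Omega$ and crosses no multiple of $K$. Each window receives $O(\ell/q^2)$ displaced values.

An edge of $\cD$ is \emph{mobile} if neither end is touched or displaced. This includes all raised and lowered edges. An unreserved vertex is \emph{fixed} if it is not on a mobile edge. The values of all fixed vertices lie in $\Omega$.

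Consider a window $I$. Every edge of $\cD$ with original value in $I$ has an end that is touched, displaced or on a mobile edge. By (O2), the number of fixed vertices with current value in $I$ is therefore at most
\[
(1+q^{-2})|I|-|I|/(70d)+O(\ell/q^2)\le(1-1/q)|I|.
\]
Give the fixed vertices distinct targets in the windows that contain their values. The unused elements of $\Omega$ are \emph{free}. They form at least a $1/q$ fraction of each window, and there are exactly two for each mobile edge.

Order the mobile edges by class. Within a class, put the lowered edges first and the raised edges last. Hand out the free integers to them in increasing order, two to each edge, as the targets of its ends.

\begin{claim}\label{cl:mobile}
If a mobile edge receives $t<t'$, then $t'-t\le4\ell$, and some weight in $[p,K-p]$ on this edge gives both ends the value $t$.
\end{claim}
\begin{proof}
The first assertion holds because every window contains a free integer. For the second, let the edge have class $k$. Let $\zeta$ be $\omega$ if it is raised, $-\omega$ if it is lowered, and $0$ otherwise. By (O3), it suffices to show that
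\begin{equation}\label{eq:range}
kK+dp\le t-\zeta\le(k+1)K-dp .
\end{equation}

Fix $1\le j\le d-1$. By (O1), there are $jK+O(\mu)$ unreserved vertices with original value below $jK$. Up to $O(\mu)$ exceptions, these are precisely the fixed vertices with target below $jK$ and the ends of the mobile edges of class below $j$. Also $\Omega$ has $jK+O(\mu)$ elements below $jK$. So the number of free integers below $jK$ is twice the number of mobile edges of class below $j$, up to $O(\mu)$.

Free integers have density at least $1/q$ in every window. Hence the last one given to class $j-1$ and the first one given to class $j$ are within $O(q\mu)\le\omega/2$ of $jK$.

The raised edges of class $k$ take the last $2\omega$ integers of that class. These lie between $(k+1)K-O(q\omega)$ and $(k+1)K+\omega/2$, which gives \eqref{eq:range} for them. Lowered edges are symmetric. Any other edge of class $k$ has $t\ge kK+\omega$ if $k\ge1$, and $t\le(k+1)K-\omega$ if $k\le d-2$. The two remaining bounds follow from $\Omega\subseteq[2dp,Kd-2dp]$.
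\end{proof}

Set the weights of the mobile edges as in Claim~\ref{cl:mobile}. The \emph{error} $e(v)$ of a vertex is its target minus its value. Every unreserved vertex now has $|e(v)|\le4\ell$.

\paragraph{Step 3.} Colour each cell tree $T$ properly by $\sigma=\pm1$, and put $I_T=\sum\sigma(v)e(v)$, summed over its unreserved vertices. Then $|I_T|+2\le8dR\ell+2\le N$.

We split $J$ into pairs, one for each balancing edge. An edge that receives $t<t'$ gets weight $t-(d-1)p\in[p,K-p]$, so both its ends have value $t$. We may choose which end has target $t'$. The edge thus adds either $t'-t$ or $t-t'$, as we wish, to the signed sum of the errors in its cell.

For each cell $T$, first choose two pairs with differences $2$ and $|I_T|+2$. With suitable signs they cancel $I_T$. We require that the $4N$ chosen integers are distinct, that no two are consecutive, and that they avoid the three smallest elements of $J$. A greedy choice works, since a pair has at least $27N-3$ possible positions and at most $24N$ are forbidden.

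Pair the other $24N$ elements of $J$ in increasing order. All $12N$ differences are $1$ or $2$. However these pairs are distributed, the sum of all errors is even, since the sum of $\Theta$ and the sum of the values are even. In each cell, the errors of the unreserved vertices and of the first two pairs have an even sum. Hence the $12N$ differences have an even sum. It follows that an even number of them equal $1$ and an even number equal $2$.

We can therefore group these pairs into $6N$ couples of equal difference. Give six couples to each cell, using opposite signs within each couple. Now $\sum\sigma(v)e(v)=0$ in every cell, and $\sum|e(v)|=O(dR\ell)\le p/2$ there.

From each cell tree, delete its leaf in $X$ if it has one; such a leaf has no error. All remaining tree edges have weights in $[p,K-p]$. By Lemma~\ref{lem:tree}, changing them by at most $p$ removes all errors. The set of values is now $\Theta$, which proves Theorem~\ref{thm:small}.\qed

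\subsection{Proof of Theorem \ref{thm:main}}
The case $d=2$ follows from the bound $\lceil n/2\rceil+9$ of~\cite{FL}. Let $d\ge3$, and take $A\ge2$ as in Theorem~\ref{thm:small}. We first observe that
\begin{equation}\label{eq:poly}
s(G)\le n/d+O(1)\qquad\text{whenever }n\le d^{5A}.
\end{equation}
For $n\le d^{6/5}$ this is Theorem~\ref{thm:PW} with $\beta=1/5$. Otherwise Theorem~\ref{thm:large} with $\eps=1/(5A)$ covers all but finitely many graphs.

For disjoint $d$-regular graphs we have $s(G'\cup G'')\le s(G')+s(G'')$, as one sees by adding $s(G')$ to all weights of $G''$. Theorem~\ref{thm:small} handles the union of the components with at least $r=d^A$ vertices. So we may assume that all components have fewer than $r$ vertices and, by \eqref{eq:poly}, that $n>d^{5A}$.

Split $G$ into unions of components $G_0,G_1,G_2$, of orders $n_0,n_1,n_2$, with $10dr^2\le n_1,n_2\le11dr^2$. For $i=1,2$ put $K_i=s(G_i)-1$. By \eqref{eq:lower} and \eqref{eq:poly}, $9r^2\le K_i\le n_i/d+O(1)$. Let $K_0=\lceil(n_0+2)/d\rceil$. Give $G_1$ distinct values using weights in $[0,K_1]$, and give $G_2$ distinct values using weights in $[K_1+K_0,K_1+K_0+K_2]$. The $n_0+1$ integers following $dK_1$ are then unused, and we assign them to the components of $G_0$ in turn.

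A component of order $m$ takes the $m-1$ smallest available integers, together with whichever of the next two makes the sum even. By induction, the available integers are always consecutive, except possibly for one missing integer after the smallest. So the choice is possible, and $n_0+1$ integers suffice.

If the component is not bipartite, assign its integers arbitrarily as targets. If it is bipartite, its sides have equal size $m/2\ge3$. Pair its integers in increasing order. All differences are $1$, except that the first and the last may be $2$, and their sum is even. Such differences can be signed to sum to zero. Hence we can give one integer of each pair to each side so that the two sides have equal sums.

Let $t$ be the smallest target of the component, and give all its edges weight $\lfloor t/d\rfloor\in[K_1,K_1+K_0]$. The errors have total size at most $m(m+d)\le2r^2$ and satisfy the hypotheses of Lemma~\ref{lem:tree}. They can thus be removed by changing weights by at most $4r^2$, which keeps all weights in $[0,K_0+K_1+K_2]$. Therefore $s(G)\le K_0+K_1+K_2+1\le n/d+O(1)$.\qed

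\section{Conclusion and remarks}
Theorem~\ref{thm:main} settles Conjecture~\ref{conj}. We have not computed $C$ or $A$, and the values our proof would give are very large. Some lower bound on the order of the components is needed in Theorem~\ref{thm:small}, since $s(K_{d,d})=4$ for odd $d\ge3$~\cite{Gy}, whereas the formula gives $3$. It would be interesting to find the best $C$ in Theorem~\ref{thm:main}.

We do not prove the more general conjecture, discussed in~\cite{PW2}, that $s(G)\le n/\delta+C$ for graphs with minimum degree $\delta\ge1$ and no isolated edges. Regularity is used both in our concentration estimates and in Lemma~\ref{lem:factor}.

\end{document}
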